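\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}
\newcommand{\bS}{\mathbb S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Poisson kernel embeddings in higher rank]
{Volume minimizing Poisson kernel embeddings of symmetric spaces of higher rank}
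\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/K$ be an irreducible symmetric space of noncompact type and $B$ its Furstenberg boundary. The square root of the Poisson kernel maps $X$ minimally into the unit sphere of $L^2(B)$. Besson, Courtois and Gallot proved that this map is calibrated when $X$ has rank one. We construct a calibration in every rank, for all but finitely many $X$. Thus every compact piece of the image has least volume among oriented fillings of its boundary. In sufficiently large rank the same holds for every boundary $G/P$. The calibration is invariant under a parabolic subgroup of $G$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Plateau problem for the orbit of the spherical vector in a principal series representation. Let $X=G/K$ be an irreducible symmetric space of noncompact type, of dimension $n$ and rank $r$, and let $B=G/P$ be one of its boundaries. The orbit of the constant function in $L^2(B)$ is described by the map
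\[
u\colon X\to \bS\subset L^2(B),\qquad u(x)=\sqrt{p(x,\cdot)},
\]
where $p$ is the Poisson kernel and $\bS$ the unit sphere. It is a homothetic minimal immersion, and the problem is to decide whether it minimizes volume. For a minimal parabolic subgroup $P$ we shall prove that it does, as soon as $n$ exceeds an absolute constant. There is no condition on the rank. For $r$ larger than an absolute constant we obtain the same result for all $P$.

The map $u$ is the basic object in the work of Besson, Courtois and Gallot on spherical volume and minimal entropy \cite{BCG1,BCG2}. In rank one they calibrated it by a $G$-invariant form; see also \cite{Ru} for the Cayley plane. Their methods were extended to products of rank one spaces in \cite{CF1,BCG3}, and products of hyperbolic planes are studied in \cite{Me}. For irreducible spaces of higher rank, Connell and Farb \cite{CF2} bounded the Jacobian of the barycenter map, with a few exceptions, but not by the sharp constant. The associated Plateau problem in Hilbert spheres has been developed by Song \cite{So1,So2}. To our knowledge there was no irreducible space of rank at least two for which $u$ was known to minimize volume.

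Our competitors may be arbitrarily large and may have any topology, but they agree with $u$ outside a compact set. Since $X$ has compact quotients of arbitrarily large injectivity radius, this minimizing property is necessary for $u$ to realize the spherical volume of all compact quotients. It is not sufficient, and we do not prove the minimal entropy conjecture. See Remark \ref{rem:limits} for the exact scope.

We use Lawlor's idea \cite{La} of a calibration which vanishes outside a thin tube. A projection followed by a shrinking of the target appears also in the work of Burago and Ivanov \cite{BI}. In our setting the shrinking is along the gradient of a fixed Busemann function. On the Furstenberg boundary this alone does not work: to second order it compensates exactly for the curvature of the sphere, and nothing is left for the second fundamental form of $u$. We therefore add a small average of gradients of other Busemann functions, weighted by the square of the normal vector. This is a nonlinear version of the construction of Hardy weights from two positive solutions; cf.\ \cite{DFP}. The resulting gain is degenerate near one point of $B$. It is nevertheless sufficient, because the second fundamental form lies in the $K$-types of $S^2\fp$, and these functions carry very little mass near any single point.

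The plan is the following. Section 2 recalls the map $u$. In Section 3 we estimate its second fundamental form by using the action of $\fp$ on $L^2(B)$. The calibration is constructed in Section 4 under one numerical condition. In Section 5 we verify that condition and obtain the main result, Theorem \ref{main}. The root data that we need are collected in Appendix A.

\subsection*{Notation}
The following symbols keep their meaning throughout.
\begin{enumerate}
\item $\fg=\fk+\fp$, a Cartan decomposition; $o=eK$; $n=\dim\fp$; $r$, the rank.
\item $B=G/P$, realized as a $K$-orbit of unit vectors $\theta\in\fp$; $d\theta$, its $K$-invariant probability measure.
\item $b_\theta$, the Busemann function of $\theta$; $Q_\theta$, its Hessian at $o$ rescaled to have trace $n$.
\item $S^2_0\fp$, the trace-free symmetric endomorphisms of $\fp$, with the Hilbert--Schmidt norm $|S|$; $\|\cdot\|$, the operator norm or the $L^2$-norm.
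\item $\cH=L^2(B)\oplus\cH'$, with $\cH'$ any real Hilbert space, possibly zero; $\bS$, the unit sphere of $\cH$.
\item $\II$, the second fundamental form of $u$ in $\bS$; $A_w$, the shape operator of a normal vector $w$.
\item $\mu,\sigma,\Lambda$, the constants of Definition \ref{def:const}.
\end{enumerate}

\section{Preliminaries}

The facts on symmetric spaces used here are standard; see \cite{Eb,He1,He2}. All function spaces are real.

\subsection{Busemann functions and the boundary $B=G/P$}
Let $G$ be a connected noncompact simple Lie group with finite center. Fix a maximal abelian subspace $\fa\subset\fp$, a system of positive restricted roots, and a proper standard parabolic subgroup $P$. Let $\rho_P$ be the half sum of the roots in the nilradical of $P$, counted with multiplicities. For minimal $P$ we write $\rho_P=\rho$. If $H\in\fa$ is the unit vector in the direction of $\rho_P$, then $B=G/P$ is identified with $\Ad(K)H$.

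For $\theta\in B$ let $b_\theta$ be the Busemann function of the ray $\exp(s\theta)o$, with $b_\theta(o)=0$. It is smooth and convex, and
\[
\nabla b_\theta(o)=-\theta,\qquad
\nabla^2b_\theta(o)=\big((\ad\theta)^2|_{\fp}\big)^{1/2},\qquad
\Delta b_\theta\equiv 2|\rho_P|.
\]
\emph{We scale the metric of $X$ so that $|\rho_P|=\sqrt n$}, and put
\[
Q_\theta=\frac{\sqrt n}{2}\,\nabla^2b_\theta(o).
\]
Then $Q_\theta\ge0$, $Q_\theta\theta=0$ and $\tr Q_\theta=n$. For $g\in G$ we have
\begin{equation}\label{equiv}
\nabla b_{g\theta}(gx)=g_*\nabla b_\theta(x),\qquad
g_*(d\theta)=e^{-2\sqrt n\,b_\theta(go)}\,d\theta .
\end{equation}
As $K$ acts irreducibly on $\fp$,
\begin{equation}\label{iso}
\int_B\la v,\theta\ra^2d\theta=\frac{|v|^2}{n},\qquad v\in\fp .
\end{equation}

\subsection{The orbit of the spherical vector}
The group $G$ acts orthogonally on $L^2(B)$ by
\[
\pi(g)\varphi(\theta)=e^{-\sqrt n\,b_\theta(go)}\varphi(g^{-1}\theta).
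\]
We let it act trivially on $\cH'$. The map to be studied is
\[
u\colon X\to\bS,\qquad u(go)=\pi(g)1,\qquad u(x)(\theta)=e^{-\sqrt n\,b_\theta(x)} .
\]

\begin{lemma}\label{lem:u}
The map $u$ is an isometric minimal immersion. At the base point $du(v)=\sqrt n\la v,\theta\ra$, and the contraction of the second fundamental form with a symmetric endomorphism $S$ of $\fp$ is the function
\begin{equation}\label{II}
\II(S)(\theta)=n\la S\theta,\theta\ra-2\la S,Q_\theta\ra+\tr S .
\end{equation}
For each geodesic $\gamma$ the function $s\mapsto\la u(\gamma(s)),u(\gamma(0))\ra$ is nonincreasing on $[0,\infty)$.
\end{lemma}

\begin{proof}
Differentiation gives the formula for $du$ and $\nabla^2u(o)=n\,\theta\otimes\theta-2Q_\theta$. By \eqref{iso} and equivariance, $u$ is isometric. Hence $\II(v,v')=\nabla^2u(v,v')+\la v,v'\ra u$, which is \eqref{II}. In particular $\II(I)=0$.

Using the transvections along $\gamma$ we write
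\[
\la u(\gamma(2s)),u(\gamma(0))\ra
=\int_B\exp\Big(-\sqrt n\,\big[b_\theta(\gamma(s))+b_\theta(\gamma(-s))\big]\Big)d\theta .
\]
The expression in square brackets is even and convex in $s$, so it is nondecreasing for $s\ge0$.
\end{proof}

\section{The $\fp$-action on $L^2(B)$ and the second fundamental form}

\subsection{Recursion for moments}
For $v\in\fp$ and $F\in C^1(B)$, equation \eqref{equiv} gives
\[
\pi(v)F=\sqrt n\,\la v,\theta\ra F-\frac{2}{\sqrt n}\,dF_\theta(Q_\theta v).
\]
Indeed, $g_s=\exp(sv)$ realizes parallel transport along $g_so$, and $g_s^{-1}\theta=-(g_s)_*^{-1}\nabla b_\theta(g_so)$. The operator $\pi(v)$ is skew symmetric. Pairing with the constant function, we find
\begin{equation}\label{parts}
n\int_B\la v,\theta\ra F\,d\theta=\int_B dF_\theta(Q_\theta v)\,d\theta .
\end{equation}

\begin{definition}\label{def:const}
Put
\[
\mu=\|Q_\theta\|\ge1,\qquad
\sigma=\max_{S\in S_0^2\fp,\ |S|=1}\int_B\la S,Q_\theta\ra^2d\theta .
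\]
Let $\Lambda\in[1,\infty]$ be the least number such that
\begin{equation}\label{Lambda}
\int_B\frac{\II(S)^2}{1+\la e,\theta\ra}\,d\theta\le\Lambda|S|^2,\qquad
\int_B\frac{n^2\la S\theta,\theta\ra^2}{1+\la e,\theta\ra}\,d\theta\le\Lambda|S|^2
\end{equation}
for all $S\in S_0^2\fp$ and all unit vectors $e\in\fp$.
\end{definition}

Averaging \eqref{Lambda} over $\pm e$ gives $\|\II(S)\|^2\le\Lambda|S|^2$. Since $\II(I)=0$, it follows that
\begin{equation}\label{curv}
\|\II(v,v)\|^2\le\Lambda,\qquad |v|=1 .
\end{equation}

\begin{lemma}\label{lem:moments}
Suppose $n\ge4\mu$. Let $e\in\fp$ be a unit vector and $z=\la e,\theta\ra$. Then
\[
\int_B\frac{z^4}{1-z^2}\,d\theta\le\frac{6\mu}{n^2}.
\]
\end{lemma}

\begin{proof}
Put $M_j=\int z^{2j}d\theta$ and $k=n/\mu$. Since $Q_\theta\theta=0$, we have $\la Q_\theta e,e\ra\le\mu(1-z^2)$. Formula \eqref{parts} with $v=e$ and $F=z^{2j+1}$ yields $kM_{j+1}\le(2j+1)(M_j-M_{j+1})$. Equivalently,
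\[
(k-2)M_{j+1}\le(2j+1)M_j-(2j+3)M_{j+1}.
\]
Summation over $j\ge1$ gives $(k-2)\sum_{j\ge2}M_j\le3M_1=3/n$. Finally $k-2\ge k/2$.
\end{proof}

\subsection{A weighted bound}

\begin{proposition}\label{prop:Lambda}
If $n\ge4\mu$, then $\Lambda\le40\sigma+140\mu$.
\end{proposition}

\begin{proof}
Let $S\in S_0^2\fp$ with $|S|=1$. Put $\phi=n\la S\theta,\theta\ra$ and $q=\la S,Q_\theta\ra$, so that $\II(S)=\phi-2q$. Apply \eqref{parts} with $v=v_i$ and $F=\la S\theta,v_i\ra\phi$, and sum over an orthonormal basis $\{v_i\}$. By \eqref{iso},
\[
\|\phi\|^2=\la q,\phi\ra+2n\int_B\la Q_\theta S\theta,S\theta\ra\,d\theta
\le\sqrt\sigma\,\|\phi\|+2\mu .
\]
Thus $\|\phi\|^2\le\sigma+4\mu$ and $\|\II(S)\|^2\le10\sigma+8\mu$. Pointwise we have $|\phi|\le n$ and $|q|\le\tr Q_\theta=n$.

Let $\Xi$ be either $\phi$ or $\II(S)$. Then $|\Xi|\le3n$, and
\[
\frac1{1+z}\le\frac2{1-z^2}\le4+\frac{2z^4}{1-z^2}.
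\]
Lemma \ref{lem:moments} now gives $\int\Xi^2/(1+z)\,d\theta\le4(10\sigma+8\mu)+108\mu$.
\end{proof}

\section{A vanishing calibration for $u(X)$}

In this section we assume
\begin{equation}\label{hyp}
n\ge4000\,\Lambda .
\end{equation}

\subsection{The nearest point projection}
Define $t_*$ and $t_1,t_2\in(0,\pi/2)$ by
\[
t_*=\frac{\pi}{2\sqrt n},\qquad
\sin^2t_1=\frac{3}{4(1+\Lambda)},\qquad
\sin^2t_2=\frac1{1+\Lambda}.
\]
Then $t_*<t_1<t_2$. Let $U\subset\bS$ be the open set of those $\varphi$ for which $\la\varphi,u(x)\ra>\cos t_1$ for some $x\in X$.

\begin{lemma}\label{lem:tube}
For $\varphi\in U$ the function $\chi=\la\varphi,u(\cdot)\ra$ has exactly one critical point $x(\varphi)$ in $\{\chi>\cos t_1\}$. It is a nondegenerate global maximum and depends smoothly on $\varphi$. In particular $u$ is an embedding.
\end{lemma}

\begin{proof}
Let $\gamma$ be a unit speed geodesic and $c=u\circ\gamma$. Then $c''=-c+\II(\gamma',\gamma')$, so $\|c''\|^2\le1+\Lambda$ by \eqref{curv}. The function $\psi(s)=\la c(s),c(0)\ra$ is even, and $\la c(s),c(s')\ra=\psi(s-s')$. Therefore $\psi''(0)=-1$ and $\psi^{(4)}(s)=\la c''(s),c''(0)\ra\le1+\Lambda$. For $s_0^2=6/(1+\Lambda)$, Taylor's formula gives
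\[
\psi(s_0)\le1-\frac{3}{2(1+\Lambda)}=\cos2t_1 .
\]
By the monotonicity in Lemma \ref{lem:u}, any two points of $\{\chi>\cos t_1\}$ are at distance less than $s_0$. In particular $\chi$ attains its maximum.

Write $\chi=\cos\alpha$ with $0\le\alpha\le\pi$. Along any unit speed geodesic,
\begin{equation}\label{concave}
\chi''\le-\cos\alpha+\sqrt\Lambda\,\sin\alpha=\frac{\sin(\alpha-t_2)}{\sin t_2}.
\end{equation}
Thus $\chi''<0$ wherever $\chi>\cos t_2$. For $\alpha\ge t_2$ we have $\sin t_2\sin(\alpha-t_2)\le\cos t_2-\cos\alpha$, and hence $\chi''\le(1+\Lambda)(\cos t_2-\chi)$.

Join two points of $\{\chi>\cos t_1\}$ by a geodesic segment, and let $\chi_0$ be the minimum of $\chi$ on it. Suppose $\chi_0\le\cos t_2$. Then $\chi''\le(1+\Lambda)(\cos t_2-\chi_0)$ on the whole segment. Comparison with the chord gives
\[
\chi_0>\cos t_2-\frac{s_0^2}{8}(1+\Lambda)(\cos t_2-\chi_0)
=\cos t_2-\frac34(\cos t_2-\chi_0),
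\]
which is impossible. So $\chi$ is strictly concave on the segment, and the critical point is unique. It is nondegenerate by \eqref{concave}. Smoothness follows from the implicit function theorem.
\end{proof}

Each $\varphi\in U\setminus u(X)$ can now be written uniquely as
\[
\varphi=\cos t\;u(x)+\sin t\;w,\qquad x=x(\varphi),\quad 0<t<t_1,
\]
with $w$ a unit vector orthogonal to $u(x)$ and to $T=du(T_xX)$. We identify $T$ with $T_xX$. There is an orthogonal decomposition
\[
T_\varphi\bS=T\oplus\mathbb R\,\partial_t\oplus N,\qquad \partial_t=-\sin t\;u(x)+\cos t\;w,
\]
where $N$ is the orthogonal complement of $u(x)$, $w$ and $T$. Put
\[
L=\cos t\;I-\sin t\;A_w .
\]
This operator is positive definite, since $-L$ is the Hessian of $\chi$ at $x$. Differentiating the equation $\la\varphi,du_x\ra=0$, we obtain the variations of $(x,t,w)$ in the three directions:
\begin{equation}\label{variations}
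(\dot x,\dot t,\dot w)=
\begin{cases}
(v,\ 0,\ -du(A_wv)),&\dot\varphi=Lv\in T,\\
(0,\ 1,\ 0),&\dot\varphi=\partial_t,\\
(0,\ 0,\ \nu/\sin t),&\dot\varphi=\nu\in N .
\end{cases}
\end{equation}

\subsection{The form $\Omega$}
Fix a point $\infty\in B$ and an orientation of $X$, with volume form $\vol$. Put $\epsilon=1/100$ and $\tau=\sqrt n\,t$. For $0\le t\le t_*$, that is $0\le\tau\le\pi/2$, let
\[
f(t)=\cos^2\tau,\qquad h(t)=\epsilon\sin^2\tau\cos^2\tau ,
\]
and let $f=h=0$ for $t\ge t_*$. We write $w(\theta)$ for the $L^2(B)$-component of $w$. Define a tangent vector at $x(\varphi)$ by
\begin{equation}\label{Y}
Y(\varphi)=\frac{1}{2\sqrt n}\big(f(t)\,\nabla b_\infty+h(t)\,\zeta\big),\qquad
\zeta=\int_Bw(\theta)^2\big(\nabla b_\infty-\nabla b_\theta\big)\,d\theta .
\end{equation}

Near $t=0$ the functions $f$ and $h/\sin^2t$ are smooth functions of $\cos t=\la\varphi,u(x)\ra$, and $\sin t\;w=\varphi-\cos t\;u(x)$ is smooth. Hence $Y$ extends smoothly across $u(X)$. Both $f$ and $h$ vanish to second order at $t_*$, and $\{t\le t_*\}$ is closed in $\bS$. Therefore
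\[
\Theta_\varphi(\xi_1,\dots,\xi_{n-1})=\vol\big(Y(\varphi),dx(\xi_1),\dots,dx(\xi_{n-1})\big)
\]
extends by zero to an $(n-1)$-form of class $C^1$ on $\bS$. We set
\[
\Omega=d\Theta .
\]
By \eqref{equiv} this form is invariant under the stabilizer of $\infty$ in $G$. Recall that the comass of an $n$-form at a point is the supremum of its values on orthonormal $n$-frames.

\begin{theorem}\label{thm:cal}
Assume \eqref{hyp}. Then $u^*\Omega=\vol$. The comass of $\Omega$ is at most $e^{-\tau^4/100}$ at points with $t<t_*$, and $\Omega$ vanishes elsewhere.
\end{theorem}

\begin{proof}
On $u(X)$ we have $Y=\nabla b_\infty/(2\sqrt n)$, which has divergence $1$. This proves the first assertion. By continuity it remains to estimate $\Omega$ where $0<t<t_*$. Acting by $G$ changes only the point $\infty$, so we may assume $x=o$. Write
\[
e=\nabla b_\infty(o),\qquad A=A_w,\qquad s=\sin\tau,\qquad c=\cos\tau,
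\]
and put
\[
\delta=\int_Bw(\theta)^2\big(1+\la e,\theta\ra\big)d\theta\in[0,2],\qquad
y=\sqrt{\Lambda\delta/n}.
\]
At $o$ we have $\nabla b_\infty-\nabla b_\theta=e+\theta$. Consequently
\begin{equation}\label{zeta}
\la\zeta,e\ra=\delta,\qquad\int_Bw^2|e+\theta|^2d\theta=2\delta .
\end{equation}
The operator $A$ is trace-free and $\la A,S\ra=\int w\,\II(S)\,d\theta$. The Cauchy--Schwarz inequality and \eqref{Lambda} give
\begin{equation}\label{Abound}
|A|\le\sqrt{\Lambda\delta}=\sqrt n\,y,\qquad
\Big|\int_Bw\,\la A\theta,\theta\ra\,d\theta\Big|\le\frac{\sqrt{\Lambda\delta}\,|A|}{n}\le y^2 .
\end{equation}
By \eqref{hyp},
\begin{equation}\label{ysmall}
y^2\le\delta/4000,\qquad y\tau\le0.036 .
\end{equation}

\emph{Step 1: the components of $\Omega$.}
Let $\nabla Y\colon T_\varphi\bS\to T_oX$ be the covariant differential of $Y$ along the map $x$. Since $\vol$ is parallel,
\[
\Omega=\sum_i\la\nabla Y,v_i\ra\wedge x^*(\iota_{v_i}\vol)
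\]
for an orthonormal basis $\{v_i\}$ of $T_oX$. Let $\omega$ be the volume form of $T$, extended by zero on $T^\perp=\mathbb R\partial_t\oplus N$, and let $J=\det L$. By \eqref{variations}, $x^*(\iota_v\vol)=J^{-1}\iota_{Lv}\,\omega$. Hence
\[
\Omega=\frac1J\Big(a\,\omega+\sum_i\la L\eta,v_i\ra\wedge\iota_{v_i}\omega\Big),\qquad
a=\tr\big(\nabla Y|_T\circ L\big),\quad \eta=\nabla Y|_{T^\perp}.
\]
The summands are mutually orthogonal, and the comass is bounded by the Hilbert norm. Thus
\begin{equation}\label{comass}
\operatorname{comass}(\Omega)^2\le J^{-2}\big(a^2+\|L\|^2|\eta|^2\big),
\end{equation}
where $|\eta|$ is the Hilbert--Schmidt norm.

\emph{Step 2: the tangential part.}
All Busemann functions in \eqref{Y} have Laplacian $2\sqrt n$. So the variation of $x$, with $w$ fixed, contributes exactly $f$ to $a$. In the first line of \eqref{variations} we have $\dot w=-\sqrt n\la Av,\theta\ra$, and $\int w\dot w\,d\theta=0$ because $w\perp T$. It follows that
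\[
a=f-h\int_Bw\,\la A\theta,\theta\ra\,d\theta .
\]
By \eqref{Abound},
\begin{equation}\label{abound}
|a|\le c^2(1+\epsilon s^2y^2).
\end{equation}

\emph{Step 3: the normal part.}
From \eqref{variations} and \eqref{Y},
\[
\eta(\partial_t)=-sc\,\big(e-\epsilon\cos2\tau\;\zeta\big),\qquad
\eta(\nu)=\frac{\epsilon s^2c^2}{\sqrt n\,\sin t}\int_Bw\,\nu\,(e+\theta)\,d\theta,\quad\nu\in N .
\]
We have $\sqrt n\sin t\ge s$ by concavity of the sine. Since $N\perp w$, Bessel's inequality and \eqref{zeta} give
\[
\big|\eta|_N\big|^2\le\epsilon^2s^2c^2\big(2\delta-|\zeta|^2\big).
\]
Adding $|\eta(\partial_t)|^2$ and using \eqref{zeta} again, we obtain
\begin{equation}\label{etabound}
|\eta|^2\le s^2c^2(1+E),\qquad E=-2\epsilon\delta\cos2\tau+2\epsilon^2\delta .
\end{equation}
Because $\cos2\tau=1-2s^2$ and $\delta\le2$,
\begin{equation}\label{Ebound}
|E|\le0.0404,\qquad E\le-0.0198\,\delta+0.08\,\tau^2 .
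\end{equation}
The negative term here is the gain produced by $\zeta$.

\emph{Step 4: the operator $L$.}
By \eqref{Abound} we have $\|L\|\le1+y\tau$. Since $n\ge4000$, we have $\tan t\le1.02\,t$. The eigenvalues $\lambda_i$ of $\tan t\;A$ therefore satisfy
\[
\sum\lambda_i=0,\qquad\sum\lambda_i^2\le1.05\,y^2\tau^2<\tfrac14 .
\]
Using $\log(1-\lambda)\ge-\lambda-\lambda^2$ for $|\lambda|\le1/2$, we get $\log J\ge n\log\cos t-1.05\,y^2\tau^2$. The series $-\log\cos\tau=\tau^2/2+\tau^4/12+\cdots$ has nonnegative coefficients, whence
\[
n\log\cos(\tau/\sqrt n)-\log\cos\tau\ge\Big(1-\frac1n\Big)\frac{\tau^4}{12}.
\]
Consequently
\begin{equation}\label{Jbound}
J^2\ge c^2\exp\big(0.16\,\tau^4-2.1\,y^2\tau^2\big).
\end{equation}

\emph{Step 5: conclusion.}
By \eqref{ysmall} and \eqref{Ebound} we have $(1+y\tau)^2(1+E)\le1+E+2.2\,y\tau$. Also $0.4\,\tau^2\le s^2\le\tau^2$. Thus \eqref{abound} and \eqref{etabound} imply
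\begin{align*}
c^{-2}\big(a^2+\|L\|^2|\eta|^2\big)
&\le1+s^2\big(y^2+E+2.2\,y\tau\big)\\
&\le1+\tau^2\big(y^2+2.2\,y\tau+0.08\,\tau^2-0.0079\,\delta\big).
\end{align*}
Together with \eqref{comass} and \eqref{Jbound} this gives
\[
\operatorname{comass}(\Omega)^2\le
\exp\Big(\tau^2\big(3.1\,y^2+2.2\,y\tau-0.08\,\tau^2-0.0079\,\delta\big)\Big).
\]
Now $2.2\,y\tau\le0.06\,\tau^2+20.2\,y^2$, and $23.3\,y^2\le0.0079\,\delta$ by \eqref{ysmall}. The right hand side is therefore at most $e^{-0.02\tau^4}$, as claimed.
\end{proof}

\subsection{Least volume}
For a Lipschitz map $\Phi$ from a compact $n$-manifold to $\bS$, let $\Vol(\Phi)$ be the integral of its Jacobian. The next statement is the usual consequence of a calibration \cite{HL}.

\begin{corollary}\label{cor:min}
Assume \eqref{hyp}. Let $D\subset X$ be a compact domain with smooth boundary, and let $M$ be a compact oriented $n$-manifold with $\partial M=\partial D$ as oriented manifolds. If $\Phi\colon M\to\bS$ is Lipschitz and equals $u$ on $\partial M$, then
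\[
\Vol(\Phi)\ge\Vol(u|_D).
\]
In case of equality, $\Phi$ takes values in $u(X)$ at almost every point where its Jacobian is nonzero.
\end{corollary}

\begin{proof}
Near each point of $M$ the form $\Phi^*\Theta$ is either zero or the pullback of a smooth form on $TX$ by the Lipschitz map $(x,Y)\circ\Phi$. Stokes' theorem therefore applies, and
\[
\Vol(u|_D)=\int_Du^*\Omega=\int_{\partial D}u^*\Theta=\int_M\Phi^*\Omega\le\Vol(\Phi).
\]
The last assertion holds because the comass of $\Omega$ is less than $1$ off $u(X)$.
\end{proof}

\section{Symmetric spaces of large dimension}

There are only finitely many exceptional spaces, so we take $X$ to be one of the classical spaces in Table \ref{tab}. We have to bound $\mu$ and $\sigma$. The eigenvalues of $Q_H$ are $0$, with multiplicity $r$, and the numbers
\begin{equation}\label{eig}
n\,\frac{\alpha(H)}{2\rho(H)},\qquad\alpha>0,
\end{equation}
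with the root multiplicities. Here $H$ may be replaced by any positive multiple.

\subsection{The $K$-types of $S^2_0\fp$}

\begin{lemma}\label{lem:sigma}
We always have $\sigma\le|Q_H-I|^2$. If $r\ge7$, then
\[
\sigma\le\frac{2\,|Q_H-I|^2}{r(r-1)}.
\]
\end{lemma}

\begin{proof}
The number $\sigma$ is the largest eigenvalue of the operator
\[
\int_B(Q_\theta-I)\otimes(Q_\theta-I)\,d\theta
\]
on $S^2_0\fp$. This operator is nonnegative, commutes with $K$, and has trace $|Q_H-I|^2$. It suffices to show that, for $r\ge7$, every nonzero $K$-submodule of $S_0^2\fp$ has dimension at least $r(r-1)/2$.

In these ranks $[\fk,\fk]$ acts irreducibly on the real vector space $\fp$, so it fixes no nonzero element of $S_0^2\fp$. Each simple ideal of $\fk$ is $\mathfrak{so}(k)$, $\mathfrak{su}(k)$ or $\mathfrak{sp}(k)$ with $k\ge r$. Under such an ideal the complexification of $S^2\fp$ consists of tensors of degree two or four in the standard representation and its dual. As $k\ge7$, neither the standard representation, nor its dual, nor a spin representation occurs. Every other nontrivial irreducible representation has dimension at least $k(k-1)/2$.
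\end{proof}

\subsection{The eigenvalues of $Q_H$}

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item If $P$ is minimal, then $\mu\le16$ and $|Q_H-I|^2\le1200\,r^2$.
\item If $r\ge7$ and $P$ is arbitrary, then $\mu\le6r$ and $|Q_H-I|^2\le6rn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q_H\ge0$ has trace $n$, we have $|Q_H-I|^2\le|Q_H|^2\le\mu n$. For the same reason $|Q_H-I|\le|Q_H-\gamma I|$ for every scalar $\gamma$.

(1) In type $A_r$ with multiplicity $d$ we have $2\rho=d\,(r,r-2,\dots,-r)$ and $n\le dr(r+3)/2$. Formula \eqref{eig} gives
\[
\mu\le\frac{3r(r+3)}{(r+1)(r+2)}\le3 .
\]
As $n\le5r^2$, both assertions follow.

In the other cases we use the multiplicities $(m,m',m'')$ of Table \ref{tab}. The coordinates of $2\rho$ are
\[
h_j=2m(r-j)+m'+2m'',\qquad1\le j\le r,
\]
and $n/r=1+m(r-1)+m'+m''\le2h_1$. The $h_j$ form a nonnegative arithmetic progression, so $\sum h_j^2\ge rh_1^2/4$. The eigenvalue belonging to a root $\alpha$ is $\kappa\,\alpha(h_1,\dots,h_r)$, where
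\[
\kappa=\frac{n}{\sum h_j^2}\le\frac8{h_1}.
\]
Hence $\mu\le2\kappa h_1\le16$.

Take $\gamma=\kappa h_1$. The $m'r$ eigenvalues belonging to the roots $\varepsilon_j$ differ from $\gamma$ by at most $16m(r-1)/h_1$. Since $h_1^2\ge8m(r-1)m'$, they contribute at most $32\,mr(r-1)\le128\,r^2$ to $|Q_H-\gamma I|^2$. There are at most $4r^2$ other eigenvalues, and each differs from $\gamma$ by at most $16$. The total is at most $1152\,r^2$.

(2) Let $\beta$ be the highest root, and let $H_1,\dots,H_r$ be the basis of $\fa$ dual to the simple roots. For a classical root system $\beta(H_i)\le2$. The number $2\rho(H_i)$ is at least the total multiplicity of the positive roots that involve the $i$-th simple root. In type $A_r$ this multiplicity is at least $dr$. In the other types it is at least $m(r-2)+m'+m''$, on account of the roots $\varepsilon_1$, $2\varepsilon_1$ and $\varepsilon_1+\varepsilon_j$ with $2\le j\le r-1$. In both cases $2\rho(H_i)\ge n/(3r)$. Since $H$ is a nonnegative combination of the $H_i$, we conclude that $\mu=n\beta(H)/2\rho(H)\le6r$.
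\end{proof}

\subsection{The main result}

\begin{theorem}\label{main}
There are absolute constants $n_0$ and $r_0$ with the following property. Let $X=G/K$ be an irreducible symmetric space of noncompact type, of dimension $n$ and rank $r$. Suppose that either
\begin{enumerate}
\item $B$ is the Furstenberg boundary of $X$ and $n\ge n_0$, or
\item $B=G/P$ for any proper parabolic subgroup $P$, and $r\ge r_0$.
\end{enumerate}
Then the square root of the Poisson kernel is a calibrated embedding of $X$ in the unit sphere of $L^2(B)$, and in the unit sphere of any larger Hilbert space. The calibration can be chosen invariant under the stabilizer of any given point of $B$. In particular every compact domain of $X$ minimizes volume in the sense of Corollary \ref{cor:min}.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:Lambda}, condition \eqref{hyp} holds whenever
\begin{equation}\label{criterion}
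n\ge10^6(\mu+\sigma).
\end{equation}
We may assume that $X$ is classical. In case (1), Lemmas \ref{lem:sigma} and \ref{lem:Q} bound $\mu+\sigma$ by an absolute constant; for $r\le6$ one uses the first inequality of Lemma \ref{lem:sigma}. So \eqref{criterion} holds for large $n$.

In case (2) the same lemmas give $\sigma\le12n/(r-1)$. They also give $\mu\le6r\le12n/r$, because $n\ge r^2/2$. So \eqref{criterion} holds for large $r$. Now apply Theorem \ref{thm:cal} and Corollary \ref{cor:min}.
\end{proof}

\begin{remark}\label{rem:limits}
The constants $n_0$ and $r_0$ are effective, but the values given by our estimates are very large. The finitely many spaces of higher rank with $n<n_0$, which include the exceptional ones, remain undecided. Moreover $\Omega$ is invariant only under a parabolic subgroup. It does not descend to compact quotients of $X$, and so it gives no lower bound for their spherical volume or minimal entropy.
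\end{remark}

\appendix
\section{Root data of the classical symmetric spaces}

In Table \ref{tab}, $\mathbb F$ is $\mathbb R$, $\mathbb C$ or $\mathbb H$, $d=\dim_{\mathbb R}\mathbb F$, and $j\in\{0,1\}$. The algebra $\mathfrak{su}(k;\mathbb F)$ is $\mathfrak{so}(k)$, $\mathfrak{su}(k)$ or $\mathfrak{sp}(k)$, respectively. In the first row the restricted root system is $A_r$ and all roots have multiplicity $d$. In the other rows the roots $\varepsilon_i\pm\varepsilon_k$, $\varepsilon_i$, $2\varepsilon_i$ have multiplicities $m$, $m'$, $m''$. Thus $1\le m\le4$ and $m''\le3$. See \cite[Ch.~X]{He1}.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
$G$ & $[\fk,\fk]$ for $r\ge7$ & $(m,m',m'')$\\
\hline
$SL(r+1,\mathbb F)$ & $\mathfrak{su}(r+1;\mathbb F)$ & type $A_r$\\
\hline
$SU(r,q;\mathbb F)$, $q\ge r$ & $\mathfrak{su}(r;\mathbb F)+\mathfrak{su}(q;\mathbb F)$ & $(d,\ d(q-r),\ d-1)$\\
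\hline
$Sp(r,\mathbb R)$ & $\mathfrak{su}(r)$ & $(1,0,1)$\\
\hline
$Sp(r,\mathbb C)$ & $\mathfrak{sp}(r)$ & $(2,0,2)$\\
\hline
$SO(2r+j,\mathbb C)$ & $\mathfrak{so}(2r+j)$ & $(2,2j,0)$\\
\hline
$SO^*(4r+2j)$ & $\mathfrak{su}(2r+j)$ & $(4,4j,1)$\\
\hline
\end{tabular}
\medskip
\caption{Classical symmetric spaces $G/K$ of rank $r$}
\label{tab}
\end{table}

\end{document}
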